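\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathfrak e}
\newcommand{\LL}{\mathcal L}
\newcommand{\AAA}{\mathcal A}
\newcommand{\nn}{\mathbf n}
\newcommand{\av}{\operatorname{Av}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent$\bullet\quad$\textbf{#1}\par\nopagebreak\smallskip}

\title{Stable blowup of wave maps in two dimensions, without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that finite time blowup for energy-critical wave maps on $\R^{1+2}$ can occur on an open set of data, with no symmetry assumption. The target is $S^1\times S^2$ with a warped metric, which may be arbitrarily close to the product metric. If a smooth solution has degree one, its energy is close to the minimum in its homotopy class, and its value at infinity lies away from the minimal sphere, then it blows up in both time directions. The lifespan is at most the radius of the support of the data. These conditions are open in the energy topology, so large data global regularity is not generic in the critical dimension.
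\end{abstract}

\section{Introduction}

Fix a smooth $2\pi$-periodic function $f$ with
$$f(0)=1,\qquad f>1\ \text{ on }\R\setminus2\pi\Z,\qquad \mu:=f''(0)>0 ,$$
for instance $f(\theta)=1+\mu(1-\cos\theta)$. All constants may depend on $f$. Let $N$ be the compact manifold $(\R/2\pi\Z)\times S^2$ with the metric $d\theta^2+f(\theta)g_{S^2}$. We write maps into $N$ as $\phi=(\theta,u)$, with $\theta$ lifted to $\R$ and $u\in S^2\subset\R^3$.

Put $\Box:=\Delta-\partial_t^2$ and $\LL(g):=\partial^\alpha g\cdot\partial_\alpha g=|\nabla g|^2-|g_t|^2$. A \emph{classical wave map} is a smooth solution of
\begin{equation}\label{wm}
\Box\theta=\tfrac12f'(\theta)\LL(u),\qquad \partial_\alpha\big(f(\theta)\partial^\alpha u\big)=-f(\theta)\LL(u)u
\end{equation}
on a slab in $\R^{1+2}$, whose data $\phi[0]=(\phi(0),\phi_t(0))$ equal $(\phi_\infty,0)$ outside a compact set, for some $\phi_\infty=(\theta_\infty,u_\infty)\in N$. We call such data \emph{classical}. With $\partial=(\partial_t,\nabla)$, the energy
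$$E=\frac12\int_{\R^2}|\partial\theta|^2+f(\theta)|\partial u|^2\,dx$$
is conserved, and so is the degree of $u$. In degree one we have $E\ge4\pi$. The value $4\pi$ is attained by the conformal maps onto the minimal sphere $\{\theta=0\}$.

\begin{theorem}\label{main}
For every $d>0$ there is an $\eps>0$ with the following property. Let $\phi[0]$ be classical data which equal $(\phi_\infty,0)$ outside the ball $B(0,R_0)$, and suppose that
$$\deg u=1,\qquad E\le4\pi+\eps,\qquad \dist(\theta_\infty,2\pi\Z)\ge d .$$
Then the solution does not extend to a classical wave map on $[0,R_0]\times\R^2$, nor to one on $[-R_0,0]\times\R^2$. The same is true for all classical data sufficiently close to $\phi[0]$ in $H^1\times L^2$.
\end{theorem}

Such data exist for every $\theta_\infty$ and $R_0$. Take $\phi_t(0)=0$, and let $u$ be a very concentrated stereographic map, modified to be constant for $|x|\ge\rho$. Let $\theta$ vanish for $|x|\le\rho$ and rise to $\theta_\infty$ at $|x|=R_0$ as a smoothed linear function of $\log|x|$. The energy tends to $4\pi$ as the map concentrates and $\rho\to0$.

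Small energy wave maps in two dimensions are globally smooth. This was proved by Tao \cite{Tao} for spheres and by Tataru \cite{Tat} for general targets. For large energy, Sterbenz and Tataru \cite{ST1,ST2} showed that a singularity can form only by the concentration of a harmonic sphere; see also \cite{KS}, and \cite{Gr,DJKM} for finer descriptions. Singular solutions were constructed by Krieger, Schlag and Tataru \cite{KST}, Rodnianski and Sterbenz \cite{RS}, and Rapha\"el and Rodnianski \cite{RR}. They are all equivariant, and the stability results of \cite{RS,RR} hold within the symmetry class.

This leaves the question of whether blowup in the critical dimension survives arbitrary perturbations. The closest earlier result is that of Krieger, Miao and Schlag \cite{KMS}. They perturb certain solutions from \cite{KST} without symmetry. These solutions have only $H^{1+\nu-}$ regularity, and the perturbations are much smoother and vanish near the light cone. For smooth maps into the round $S^2$ there is numerical evidence of stability \cite{FP}. On the other hand, it is widely expected that a slight rotation makes the collapsing bubble bounce; see \cite[Remark 1.6]{Kim}. In supercritical dimensions, where the blowup is self-similar, stability without symmetry was recently proved in \cite{DM}. As far as we know, Theorem \ref{main} gives the first open set of smooth blowup data on $\R^{1+2}$, for any compact target and in any Sobolev topology.

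The mechanism is as follows. The energy constraint pins a bubble, of some scale $\lambda$, near $\theta=0$. It is joined to $\phi_\infty$ by a neck whose energy is about $d^2/\log(R_0/\lambda)$. This quantity increases with $\lambda$, so the neck pulls the bubble towards collapse. The bubble can resist by spinning, which explains why no convexity argument applies directly. But a spinning bubble radiates like a dipole, and the supply of energy is finite.

We do not follow this spiral in detail. We prove instead that if a solution survives for a time $T$, then on average its deviation from a travelling harmonic map on balls of radius $r$ decays like a power of $r/T$. There is then too little energy to build a neck. The argument gives no blowup rate, and it says nothing about the round $S^2$, which has no pinning.

Several ideas come from earlier work. Topping \cite{Top} used warped products to pin a bubble in the harmonic map heat flow, and Engelstein and Mendelson \cite{EM} adapted his construction to wave maps with symmetry. Deducing blowup from a bound on necks is familiar for parabolic flows; see for instance \cite{CH}. The use of the Bogomolny factorisation, and of the repulsive potential that it produces, follows \cite{RS}. Small data null form estimates were applied to neck regions in \cite{Gr}. The substantial results that we quote are the small energy theory and the rigidity theorem of \cite{BMS}.

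\section{Notation and preliminary reduction}

We use $A\lesssim B$, $A=O(B)$ and $A\sim B$ in the usual way. Numerical subscripts on $u,h,w,\xi,\zeta$ denote spatial derivatives. Fix a radial cutoff $\chi$ which equals $1$ on $B(0,1)$ and is supported in $B(0,2)$, and put $\chi_r:=\chi(\cdot/r)$. Sums over $r$ run over powers of two.

We shall choose absolute constants $0<c\ll\gamma\ll\kappa\ll1$. The number $\eps$ is always assumed small in terms of all the other constants. A classical wave map is \emph{admissible} if it has degree one and $E\le4\pi+\eps$.

By Nash's theorem, applied to the metric of $N$ minus $\frac12(d\theta^2+g_{S^2})$, there is an isometric embedding of $N$ in a Euclidean space whose first five coordinates are $2^{-1/2}(e^{i\theta},u)$. We write $\Phi$ for the image of $\phi$, so that $\Box\Phi=-\mathcal S(\Phi)(\partial^\alpha\Phi,\partial_\alpha\Phi)$ with $\mathcal S$ the second fundamental form.

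Theorem \ref{main} follows from a statement which does not refer to the value at infinity.

\begin{theorem}\label{local}
Let $\phi$ be admissible on $[0,T]\times\R^2$, with $\int_{B(0,T)}|\nabla u(0)|^2\ge1$. Then the mean of $\theta(0)$ over $B(0,T)$ lies within $O(\eps^{c/8})$ of $2\pi\Z$.
\end{theorem}

Indeed, the data of Theorem \ref{main} obey $\int|\nabla\theta|^2\le2\eps$ and $\int_{B(0,R_0)}|\nabla u|^2\ge8\pi$. By Poincar\'e's inequality, the mean of $\theta(0)$ over $B(0,R_0)$ is $\theta_\infty+O(\sqrt\eps)$. For small $\eps$ this contradicts Theorem \ref{local} with $T=R_0$, in either time direction. The energy, the degree, the integral of $|\nabla u|^2$ over the ball, and the mean of $\theta$ modulo $2\pi$ are all continuous in $H^1\times L^2$. The same contradiction therefore arises for nearby data, with $2\eps$ in place of $\eps$.

\section{The excess, and key estimates}

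\subsection{Identities}

Let $e=\frac12|\partial\Phi|^2$ and $p=-\Phi_t\cdot\nabla\Phi$ be the energy and momentum densities. Define
$$b:=u_1+u\times u_2,\qquad q:=u\cdot(u_1\times u_2),\qquad \vec q:=\big(u\cdot(u_2\times u_t),\,u\cdot(u_t\times u_1)\big).$$
Then $|b|^2=|\nabla u|^2-2q$ and $\int q=4\pi\deg u$. The \emph{excess density} is
$$\ex:=e-q=\tfrac12\big(|\partial\theta|^2+f|u_t|^2+(f-1)|\nabla u|^2+|b|^2\big).$$
The currents $(e,p)$ and $(q,\vec q)$ are both conserved. The contribution of the round metric to $p-\vec q$ is $(-u_t\cdot b,\,u_t\cdot(u\times b))$, and it follows that $|p-\vec q|\le\ex$. Thus $(\ex,p-\vec q)$ is a conserved, future causal current.

The same construction can be made in a frame moving with velocity $v$, where $|v|\le1/10$. In the original frame, the resulting conserved causal current has time component
$$\ex_v:=(1-|v|^2)^{-1/2}(e-v\cdot p)-q .$$
It obeys $|\partial\theta|^2\lesssim\ex_v\lesssim e$ and $e\le2(\ex_v+q)$.

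Since $\LL(u)=2q+O(\ex)$ and $|f'|\lesssim(f-1)^{1/2}$, the equations \eqref{wm} give
\begin{equation}\label{hsys}
\Box u=-2u_1\times u_2+O(\ex),\qquad \Box\theta=f'(\theta)q+O(\ex).
\end{equation}
If $D_\alpha$ denotes the covariant derivative on $u^*TS^2$, they also give
\begin{equation}\label{dirac}
D_tb=D_1u_t+u\times D_2u_t,\qquad D_tu_t=D_1b-u\times D_2b+O(\ex).
\end{equation}

Finally, put $\Gamma:=f\LL(u)-2q=|b|^2+(f-1)|\nabla u|^2-f|u_t|^2$. Test the second equation in \eqref{wm} against a compactly supported $\R^3$-valued function $\xi$, and use $2qu=\partial_1(u\times u_2)-\partial_2(u\times u_1)$. This yields
\begin{equation}\label{star}
\iint(u\cdot\xi)\,\Gamma=\iint b\cdot(\xi_1+u\times\xi_2)+(f-1)\nabla u\cdot\nabla\xi-fu_t\cdot\xi_t .
\end{equation}

\subsection{The bubble}

Identify $\R^2$ with $\mathbf C$, and let $\Pi(y):=(2\bar y,|y|^2-1)/(1+|y|^2)$. A \emph{bubble} is a map $Q=\mathcal R\Pi((x-z)/\lambda)$ with $\mathcal R\in SO(3)$, $z\in\R^2$ and $\lambda>0$. It has $b=0$, and its density $q_Q=\frac12|\nabla Q|^2$ is the pullback of the area form. Bernand-Mantel, Muratov and Simon \cite{BMS} proved that every degree one map $u\in\dot H^1(\R^2;S^2)$ satisfies
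$$\inf_Q\int|\nabla(u-Q)|^2\lesssim\int|\nabla u|^2-8\pi .$$

\begin{lemma}\label{fit}
Let $\phi$ be a classical wave map of degree one with $E\le4\pi+\eta^2$, where $\eta$ is small. There are bubbles $Q_t$, with piecewise constant scale $\lambda(t)$ and centre $z(t)$, such that after a fixed multiple of $2\pi$ is subtracted from $\theta$, the following hold for every $1\le k<\infty$:
\begin{align}
&\|\partial\theta\|_2+\|u_t\|_2+\|\nabla(u-Q_t)\|_2+\big\||\theta|+|u-Q_t|\big\|_{L^k(q_{Q_t}dx)}\lesssim_k\eta,\label{fit1}\\
&\lambda(t)+|z(t)-z(s)|\lesssim\lambda(s)+\eta|t-s|.\label{fit2}
\end{align}
\end{lemma}

\begin{proof}
The gradient bounds follow from $\int\ex\le\eta^2$ and the theorem just quoted. By conformal invariance and the Poincar\'e--Sobolev inequality on $S^2$, the functions $\theta$ and $u-Q_t$ are within $O(\eta)$ of constants $\bar\theta$ and $\bar w$ in $L^k(q_{Q_t})$. As $|u|=1$, the function $2Q_t\cdot\bar w+|\bar w|^2$ is $O(\eta)$ in $L^2(q_{Q_t})$, which forces $\bar w=O(\eta)$. We also have
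$$\int(f-1)q_{Q_t}\lesssim\int(f-1)|\nabla u|^2+|\nabla(u-Q_t)|^2\lesssim\eta^2,$$
so $\bar\theta$ is within $O(\eta)$ of $2\pi\Z$.

For \eqref{fit2}, let $\varrho$ be its left side and put $g:=\min(|x-z(s)|,\varrho)$. We have $\|\vec q\|_1\lesssim\eta$ and $\|q-q_{Q_t}\|_1\lesssim\eta$. Hence
$$\varrho\lesssim\int gq_{Q_t}\le\int gq_{Q_s}+O(\eta|t-s|+\eta\varrho)\lesssim\lambda(s)+\eta|t-s|+\eta\varrho .$$
This proves \eqref{fit2}. It also shows that the multiple of $2\pi$ near $\bar\theta$ is locally constant in $t$.
\end{proof}

We record two consequences. The energy outside $B(z(t),r)$ is $O(\eta^2+\lambda(t)^2/r^2)$. Also, by Poincar\'e's inequality on a chain of balls, the $L^k$ mean of $|\theta|+|u-Q_t|$ over a ball is $O(\eta)$ times the number of doublings needed to connect that ball to $B(z(t),\lambda(t))$.

For an admissible map we apply Lemma \ref{fit} with $\eta=\sqrt\eps$, and define
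$$X_r(t):=\int_{r\le|x-z(t)|\le2r}e\,dx,\qquad Y_r(t):=\min_{|v|\le1/10}\int_{B(z(t),r)}\ex_v\,dx .$$
Thus $Y_r$ is the excess of a ball in its own rest frame. It increases with $r$, and
\begin{equation}\label{Y1}
\int_{B(z(t),r)}|\nabla\theta|^2\lesssim Y_r\le\eps,\qquad Y_{2r}\le Y_r+O(X_r).
\end{equation}
By causality and \eqref{fit2},
\begin{equation}\label{Y2}
Y_r(s)\le Y_{4r}(t)\qquad\text{if }|s-t|\le r\text{ and }r/\lambda(t)\text{ is large}.
\end{equation}

\subsection{Small energy estimates}

We shall often \emph{truncate} data across a dyadic annulus of small energy $\sigma^2$. This means choosing a circle in the annulus on which $\phi$ stays within $O(\sigma)$ of a point, and then interpolating so that the data become constant on one side of the annulus. The energy spent in the annulus is $O(\sigma^2)$.

\begin{lemma}\label{hole}
There is a $\gamma_0>0$ such that the following holds. Suppose that at some time the annulus $\{r_1\le|x|\le r_2\}$ has small energy $E_A$, and that $\ex_v$ has integral at most $\sigma^2$ over it. Then for $r_1\le r\le r_2/2$ the energy of $\{r\le|x|\le2r\}$ is
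$$O\big(\sigma^2+\max(r_1/r,\,r/r_2)^{\gamma_0}E_A\big).$$
\end{lemma}

\begin{proof}
Let $I_j$ be the energy of $A_j:=\{2^{-j}r\le|x|\le2^{j+1}r\}$. Truncation across the two adjacent annuli produces a map of small energy, hence of degree zero. So $|\int_{A_j}q|\lesssim I_{j+1}-I_j$. Since $e\le2(\ex_v+q)$, we get $I_j\lesssim\sigma^2+I_{j+1}-I_j$. Now iterate.
\end{proof}

The next lemma is where the theory of \cite{Tao,Tat} enters.

\begin{lemma}\label{null}
Suppose that a smooth wave map has small energy $\sigma^2$ in $B(x_0,4\varrho)$ at time $t_0$. If $g$ is supported in $\{|t-t_0|\le\varrho,\ |x-x_0|\le\varrho\}$, then for all indices $i,j$,
$$\Big|\iint g\,\partial^\alpha\Phi^i\partial_\alpha\Phi^j\Big|\lesssim\sigma^2\varrho^{1/2}\|\nabla g\|_{L^2_{t,x}}.$$
\end{lemma}

\begin{proof}
By truncation and finite speed of propagation, we may assume that the total energy is $O(\sigma^2)$. By \cite{Tat}, the solution is then global and smooth, and its Littlewood--Paley pieces obey $\sum_k\|\Phi_k\|_S^2\lesssim\sigma^2$. For some $\delta_0>0$, the space $S$ satisfies
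$$\|P_k(\partial^\alpha\Phi^i_{k_1}\partial_\alpha\Phi^j_{k_2})\|_{L^2_{t,x}}\lesssim2^{\frac12\min(k_1,k_2)}2^{-(\frac12+\delta_0)(\max(k_1,k_2)-k)}\|\Phi_{k_1}\|_S\|\Phi_{k_2}\|_S .$$
Both facts are recorded in \cite[Theorem 1.1 and Proposition 2.3]{ST1}. Summing, we find that the null form is $O(\sigma^2)$ in $L^2_t\dot H^{-1/2}_x$. Finally, $\|g(t)\|_{\dot H^{1/2}}\lesssim\varrho^{1/2}\|\nabla g(t)\|_2$.
\end{proof}

We also use the standard local energy decay estimate for free waves $V$ on $\R^{1+2}$:
\begin{equation}\label{led}
\int_\R\int_{B(0,r)}|\partial V|^2\,dx\,dt\lesssim r\|\partial V(0)\|_2^2 .
\end{equation}

\subsection{The two key estimates}

The first estimate concerns the neck. It says that on average a single scale carries only a small fraction of the energy of a long annulus.

\begin{proposition}\label{neck}
For each $M\ge10$ there is a $\rho_M>0$ such that the following holds. Let $\phi$ be a smooth wave map on $[-10M,10M]\times\{\rho_M\le|x|\le20M\}$, and suppose that the integral $I$ of $e$ over this set is at most $\rho_M$. Then
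$$\int_{-M}^M\int_{1/2\le|x|\le4}e\,dx\,dt\lesssim\frac{\log M}M\,I ,$$
with a constant independent of $M$.
\end{proposition}

The second concerns the core. It says that at most times the excess near the bubble improves by a power.

\begin{proposition}\label{core}
There is an absolute constant $C_0\ge10$ such that the following holds. Let $0<\eta\le\sqrt\eps$, $\lambda_0:=\lambda(t_0)$ and $\rho:=\lambda_0\eta^{-C_0}$. Suppose that $\phi$ is admissible for $|t-t_0|\le\rho$ and that $Y_{\rho/2}(t_0)\lesssim\eta^2$. Put
$$R:=\lambda_0\eta^{-1-2\gamma},\qquad I:=\{|t-t_0|\le\lambda_0\eta^{-3/2}/100\},\qquad I_0:=\{t\in I:\lambda_0/4\le\lambda(t)\le4\lambda_0\}.$$
\begin{itemize}
\item[(a)] If $t\in I_0$ and $|s-t|\le R$, then $\lambda(t)\lesssim\lambda(s)+\eta|t-s|$. Moreover, the energy of $\{r\le|x-z(t)|\le R\}$ at time $t$ is $O(\eta^2+\lambda_0^2/r^2)$.
\item[(b)] For all $t\in I_0$ outside a set of measure $O(\eta^c|I|)$, we have $\lambda(s)\sim\lambda_0$ whenever $|s-t|\le R$, and $Y_{R/10}(t)\lesssim\eta^{2+c}$.
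\end{itemize}
\end{proposition}

Proposition \ref{neck} is proved in Section \ref{neck-sec}, and Proposition \ref{core} in Sections \ref{frame-sec} and \ref{core-sec}. Decreasing $c$ if necessary, we assume that $c\le\gamma\gamma_0$.

\section{The main proposition}

Put $\delta:=c/(2C_0)$.

\begin{proposition}[Main Proposition]\label{mainprop}
Let $\phi$ be admissible on $[-2,2]\times\R^2$, with $\lambda(t)\le\eps^{C_0}$ for all $t$. Then
$$\mathcal Y:=\int_{-1}^1\sum_{\lambda(t)\le r\le1}r^{-\delta}Y_r(t)\,dt\lesssim\eps^{c/4}.$$
\end{proposition}

Let us deduce Theorem \ref{local}. Scale and translate so that the time interval is $[-2,2]$. The hypothesis on $\nabla u$ and \eqref{fit2} give $\lambda(t)+|z(t)|\lesssim1$. Let $\bar\theta_r(t)$ be the mean of $\theta(t)$ over $B(z(t),r)$. Since $\|\partial\theta\|_2\lesssim\sqrt\eps$, the mean in the theorem equals $\bar\theta_1(t)+O(\sqrt\eps)$ for every $t$.

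Suppose that $\lambda(t)>\eps^{C_0}$ for some $t$. Then Lemma \ref{fit} gives $\bar\theta_1(t)=O(\sqrt\eps\log\frac1\eps)$, and we are done. Otherwise Proposition \ref{mainprop} supplies a time $t$ with $\sum_rr^{-\delta}Y_r(t)\lesssim\eps^{c/4}$. By \eqref{fit1}, \eqref{Y1}, Poincar\'e's inequality and Cauchy--Schwarz,
$$|\bar\theta_1(t)|\lesssim\sqrt\eps+\sum_{\lambda(t)\le r\le1}Y_r(t)^{1/2}\lesssim\eps^{c/8}.$$
This proves Theorem \ref{local}.

\section{Summation over scales: The proof of Proposition \ref{mainprop}}

Let $M$ be a large constant, to be fixed in Step 3, and put $A:=1000M/\rho_M$. Implicit constants may depend on $M$ unless we say otherwise. Since $\phi$ is smooth, $\lambda$ is bounded below on $[-2,2]$, so all the sums and integrals below are finite.

\step{Step 1. Separate the core from the neck.}

For $|t|\le3/2$, let $\rho(t)$ be the least dyadic number $\rho\in[\lambda(t),1/4]$ with $Y_\rho(t)\ge(\lambda(t)/\rho)^{2/C_0}$. If there is none, put $\rho(t):=1/4$. Define
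$$\eta(t):=(\lambda(t)/\rho(t))^{1/C_0},\qquad r_*(t):=\lambda(t)\eta(t)^{-1-\gamma}.$$
Then $\eta(t)\le\sqrt\eps$ and $Y_{\rho(t)/2}(t)\lesssim\eta(t)^2$, so Proposition \ref{core} applies with $t_0=t$. If $\rho(t)<1/4$, then also $\eta(t)^2\le Y_{\rho(t)}(t)$.

Let $|s-t|\le\rho(t)/16$. If $\rho(s)\le\rho(t)/8$, then \eqref{Y2} gives $\eta(s)^2\le Y_{\rho(s)}(s)\lesssim\eta(t)^2$. If not, then $\eta(s)\lesssim\eta(t)(\lambda(s)/\lambda(t))^{1/C_0}$. In either case,
\begin{equation}\label{rstar}
r_*(s)\gtrsim\eta(t)^{-1-\gamma}\min(\lambda(s),\lambda(t)).
\end{equation}

The boundary between the core and the neck will be the $1/A$-Lipschitz function
$$\ell(t):=\inf_{|s|\le3/2}\big(r_*(s)+|s-t|/A\big)\le r_*(t).$$
Only times with $|s-t|\le Ar_*(t)$ matter in this infimum. For these, Proposition \ref{core}(a) shows that either $\lambda(s)\gtrsim\lambda(t)$ or $|s-t|\gtrsim\lambda(t)/\eta(t)$. Together with \eqref{rstar}, this gives
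\begin{equation}\label{ell}
\ell(t)\gtrsim\lambda(t)/\eta(t).
\end{equation}
If $\lambda(s)\sim\lambda(t)$ for all these $s$, then \eqref{rstar} gives $\ell(t)\sim r_*(t)$.

Now define
$$Z(t):=Y_{2r_*(t)}(t)+\sum_{\ell(t)\le r\le A\ell(t)}X_r(t),\qquad\mathcal Z:=\int_{-1}^1\lambda(t)^{-\delta}Z(t)\,dt,\qquad\mathcal X:=\int_{-1}^1\sum_{\ell(t)\le r\le1}r^{-\delta}X_r(t)\,dt .$$
By \eqref{Y1} we have $Y_r\le Y_{2r_*}+O(\sum_{\ell\le r'<r}X_{r'})$ for every $r$. Hence
\begin{equation}\label{s1}
\mathcal Y\lesssim\mathcal Z+\mathcal X .
\end{equation}

\step{Step 2. Estimate the core.}

For dyadic $\lambda_0$ and $\eta_0$, let $\mathcal T$ be the set of $t\in[-1,1]$ with $\lambda_0\le\lambda(t)<2\lambda_0$ and $\eta_0\le\eta(t)<2\eta_0$. On $\mathcal T$ we have $\rho(t)\sim\rho_0:=\lambda_0\eta_0^{-C_0}$. Cover $\mathcal T$ by boundedly overlapping intervals $I$ as in Proposition \ref{core}, centred at points $t_0\in\mathcal T$.

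By part (a) and \eqref{ell}, we have $Z\lesssim\eta_0^2$ on $\mathcal T\cap I$. Off the exceptional set of part (b), we have $\ell\sim r_*\sim\lambda_0\eta_0^{-1-\gamma}$ and $Y_{R/10}\lesssim\eta_0^{2+c}$. Apply Lemma \ref{hole} between the radii $\lambda_0/\eta_0$ and $R/10$, where $E_A\lesssim\eta_0^2$ by part (a). It shows that $Z\lesssim\eta_0^{2+c}$ at these times. Therefore
$$\int_{\mathcal T\cap I}\lambda^{-\delta}Z\,dt\lesssim\lambda_0^{-\delta}\eta_0^{2+c}|I|=\eta_0^{c/2}\rho_0^{-\delta}\,\eta_0^2|I| .$$
If $\rho(t_0)<1/4$, then $\eta_0^2\le Y_{4\rho(t_0)}(t)$ for all $t\in I$, by \eqref{Y2}. Otherwise $\rho_0\sim1$. Only $O(1)$ of the intervals leave $[-1,1]$, and they have length $O(\rho_0)$. Summing over $I$ gives
$$\int_{\mathcal T}\lambda^{-\delta}Z\,dt\lesssim\eta_0^{c/2}\Big(\rho_0^{1-\delta}+\int_{-1}^1\sum_{r\sim\rho_0,\ \lambda(t)\le r\le1}r^{-\delta}Y_r(t)\,dt\Big).$$
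Now sum over $\lambda_0$ with $\eta_0$ fixed, and then over $\eta_0\le\sqrt\eps$. We obtain
\begin{equation}\label{s2}
\mathcal Z\lesssim\eps^{c/4}(1+\mathcal Y).
\end{equation}

\step{Step 3. Estimate the neck.}

By \eqref{ell}, the energy outside $B(z(t),\ell(t))$ is $O(\eps)$. So the scales $r\ge1/(100M)$ contribute $O(\eps)$ to $\mathcal X$. The scales $r\le A\ell(t)$ contribute at most $\mathcal Z$.

Suppose that $A\ell(t)\le r\le1/(100M)$. For $|s-t|\le10Mr$ we have $\ell(s)\le\rho_Mr/50$. By \eqref{fit2} and \eqref{ell}, we also have $|z(s)-z(t)|\le\rho_Mr/10$. Proposition \ref{neck}, rescaled by $r$ and centred at $(t,z(t))$, therefore gives
$$\int_{|s-t|\le Mr}X_r(s)\,ds\le C\,\frac{\log M}M\int_{|s-t|\le10Mr}\ \sum_{\ell(s)\le r'\le40Mr}X_{r'}(s)\,ds ,$$
with $C$ independent of $M$.

For each $r$, cover the relevant times $t$ by such intervals with bounded overlap. Then multiply by $r^{-\delta}$ and sum over $r$. Times $s$ outside $[-1,1]$ contribute $O(\sum_rr^{1-\delta}\eps)=O(\eps)$. For fixed $r'$, the sum of $r^{-\delta}$ over $r\ge r'/(40M)$ is at most $CM^\delta(r')^{-\delta}$. Hence
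$$\mathcal X\le O(\eps+\mathcal Z)+CM^{\delta-1}(\log M)\,\mathcal X ,$$
again with $C$ independent of $M$. Fix $M$ so that the last coefficient is below $1/2$.

Combining this with \eqref{s1} and \eqref{s2} gives $\mathcal Y\lesssim\eps^{c/4}(1+\mathcal Y)$. For small $\eps$ this proves the proposition. \qed

\section{Virial estimates: The proof of Proposition \ref{neck}}\label{neck-sec}

\step{Step 1. A virial inequality.}

Write $r=|x|$. For a radial multiplier $k(r)$, put $s:=k/r-k'$. Conservation of momentum gives
\begin{equation}\label{vir0}
\frac d{dt}\int k\,p\cdot\frac xr\,dx=\int k'|\Phi_t|^2+s\,|\nabla_{\rm ang}\Phi|^2-\tfrac12s\,\LL(\Phi)\,dx .
\end{equation}
Fix a smooth, bounded, nondecreasing, concave function $k_0$ which equals $r$ on $[0,8]$ and is constant for large $r$. Then $s_0:=k_0/r-k_0'$ vanishes for $r\le8$, and $0\le s_0\lesssim1/r$. Fix also a cutoff $0\le s_1\le1$ which equals $1$ on $[1/2,4]$ and is supported in $[1/4,8]$, and a cutoff $m$ which equals $1$ on $[-1,1]$ and is supported in $(-2,2)$.

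Use \eqref{vir0} with $k=k_0\chi_M$, and add $s_1/4$ times the identity $|\partial\Phi|^2=\LL(\Phi)+2|\Phi_t|^2$. Integrating against $m(t/M)$, we obtain
\begin{equation}\label{vir}
\int_{-M}^M\Big(\int_{r\le8}|\Phi_t|^2+\int_{1/2\le r\le4}e\Big)dt\lesssim\Big|\iint\sigma\,\LL(\Phi)\Big|+\frac1M\int_{-2M}^{2M}\int_{r\le2M}\big(\min(r,1)|p|+1_{r\ge M}\,e\big),
\end{equation}
where $\sigma:=m(t/M)(\frac12\chi_Ms_0+\frac14s_1)$. This weight is $O(1/r)$, and it is supported in the interior of
$$\Omega:=\{|t|\le3M,\ 1/8\le r\le3M\}.$$

\step{Step 2. Compare with a free wave.}

\begin{lemma}\label{equi}
Let $A_1\ge1$, and suppose that the energy on each time slice of $\Omega$ is at most $A_1\eta^2$, which is small. Let $\Phi_0=O(1)$ be a constant, and let $V$ be a free wave of energy $O(\eta^2)$. Suppose that
$$\|\Phi-\Phi_0\|_{L^2(\Omega)}+\|V\|_{L^2(\Omega)}\le A_1\eta,\qquad\|\Phi-\Phi_0-V\|_{L^2(\Omega)}\le\beta\eta .$$
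Then $|\iint\sigma\LL(\Phi)|\lesssim\eta^2\log M+(A_1M)^{O(1)}(\beta+\eta)\eta^2$.
\end{lemma}

\begin{proof}
We have $\LL(\Phi)=\frac12\Box|\Phi-\Phi_0|^2-(\Phi-\Phi_0)\cdot\Box\Phi$. The last term is a combination of null forms with coefficients $(\Phi-\Phi_0)\cdot\mathcal S(\Phi)$. By Lemma \ref{null}, applied on cubes of side $1/100$, it contributes $(A_1M)^{O(1)}\eta^3$.

In the first term, move $\Box$ onto $\sigma$ and replace $\Phi-\Phi_0$ by $V$. This costs $O(A_1\beta\eta^2)$. What remains is $\iint\sigma\LL(V)$, which is $O(\eta^2\log M)$ by \eqref{led} and a dyadic decomposition.
\end{proof}

\step{Step 3. Remove the inner boundary.}

Fix $M$, and suppose that the proposition fails with a large constant. Then there are counterexamples $\Phi_n$ with inner radii $\rho_n\to0$ and $\eta_n^2:=I_n/M\to0$. By finite speed of propagation, their energy on each time slice of $\Omega$ is $O_M(\eta_n^2)$.

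Let $\Phi_{0,n}$ be the mean of $\Phi_n$ over $\Omega$. Along a subsequence, $(\Phi_n-\Phi_{0,n})/\eta_n$ converges in $L^2_{\rm loc}$ off the axis $r=0$. The limit $V$ obeys $\iint|\partial V|^2\le2M$. Since $\Box\Phi_n=O(\eta_n^2)$ in $L^1$, it solves $\Box V=0$ off the axis. The axis has zero $H^1$ capacity, so $V$ is an $H^1$ solution across it.

Choose a time $|t|\le M$ at which $V$ has energy $O(1)$, and extend its data from $B(0,10M)$. This shows that $V$ agrees on $\Omega$ with a global free wave of energy $O(1)$. Lemma \ref{equi} now applies with $\beta\to0$, and gives $|\iint\sigma\LL(\Phi_n)|\lesssim\eta_n^2\log M$ for large $n$.

Repeat Step 1 with $k$ multiplied by a cutoff $\psi_n(r)$ which vanishes for $r\le\rho_n$, equals $1$ for $r\ge1/4$, and obeys $|r\psi_n'|\lesssim1/|\log\rho_n|$. This gives \eqref{vir} without the first term on the left, and with an extra error $O(I_n/|\log\rho_n|)$. The last term of \eqref{vir} is $O(I_n/M)$. So the left side in the proposition is $O(I_n\log M/M)$ for large $n$, with a constant independent of $M$. This is a contradiction. \qed

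\section{Passing to the rest frame: The proof of Proposition \ref{core}}\label{frame-sec}

We reduce Proposition \ref{core} to the following statement, which is proved in the next section. If $J$ is an interval, $2J$ denotes the concentric interval of twice the length, and similarly for $10J$.

\begin{proposition}\label{rest}
Let $\eta$ be small, and put
$$W:=\eta^{-3/2},\qquad L:=\eta^{-1-3\gamma},\qquad R:=\eta^{-1-2\gamma}.$$
Let $\phi$ be a classical wave map of degree one on $[-2W,2W]\times\R^2$, with $E\le4\pi+O(\eta^2)$, $\int p\,dx=0$, $\lambda(0)\sim1$ and $z(0)=0$. Partition $[-W/4,W/4]$ into intervals $J$ of length $\sim L$. After a proportion $O(\eta^{2c})$ of the intervals is discarded, the following holds for each remaining $J$ that contains a time with $\lambda\sim1$. We have $\lambda\sim1$ and $|z|\lesssim1$ on $2J$, and
\begin{equation}\label{goal}
\frac1L\int_{2J}\int_{B(0,R)}\ex\,dx\,dt\lesssim\eta^{2+2c}.
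\end{equation}
\end{proposition}

Assume the hypotheses of Proposition \ref{core}, and normalise $t_0=0$, $z(0)=0$ and $\lambda_0=1$. The energy outside a large fixed ball is small. If $C_0\ge\max(10,4/\gamma_0)$, Lemma \ref{hole} shows that the energy at radii comparable to $\rho^{1/2}$ is $O(\eta^2)$.

Truncate the data at this radius. The new data have degree one, and $\int\ex_v\lesssim\eta^2$ for some $v$. Their energy $E$ and momentum $P$ therefore obey
$$(E^2-|P|^2)^{1/2}\le4\pi+O(\eta^2),\qquad|P|\lesssim\sqrt\eps .$$
The new solution exists for $|t|\le\rho^{1/2}/10$. Indeed, it agrees with $\phi$ near the bubble, and elsewhere it is covered by the small energy theorem and finite speed of propagation. In the frame moving with velocity $P/E$ it satisfies the hypotheses of Proposition \ref{rest}, once we have compared the scales in the two frames.

We use primes for the moving frame. In either frame, $\lambda(t)+|x-z(t)|$ is comparable to the least radius of a ball about $x$ that carries energy $2\pi$ at time $t$. The same is true with $2\pi$ replaced by any number in $[\pi,3\pi]$. The relative velocity is $O(\sqrt\eps)$, so by finite speed of propagation these radii are comparable in the two frames at any given event.

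Let $\tau(t)$ be the moving time of the event $(t,z(t))$. Apply the last remark at this event, and at the centre of the bubble at moving time $\tau(t)$, and use \eqref{fit2}. We find that $\lambda'(\tau(t))\sim\lambda(t)$, and that the event lies within $O(\lambda(t))$ of $z'(\tau(t))$. By \eqref{fit2}, the map $\tau$ is bi-Lipschitz with constants close to $1$, up to an additive error $O(\lambda)$.

Part (a) now follows from Lemma \ref{fit} in the moving frame, together with finite speed of propagation. For part (b), note that causality gives
$$Y_{R/10}(t)\le\int_{B(0,R)}\ex'(\tau)\,dx'\qquad\text{whenever }t\in I_0\text{ and }|\tau-\tau(t)|\le R/10,$$
provided that $\tau(t)$ lies in one of the remaining intervals $J$. Now apply Chebyshev's inequality to \eqref{goal}. \qed

\section{Radiation damping: The proof of Proposition \ref{rest}}\label{core-sec}

In this section $A\lessapprox B$ means that $A\lesssim B\log^{O(1)}(1/\eta)$, and $\tilde O$ is the corresponding version of $O$. Put $K\sim\eta^{-\kappa}$, a power of two, and $\eta_1:=K\eta$.

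Steps 1--3 show that the bubble is nearly at rest on most intervals. Steps 4--6 construct a background and control the oscillations around it. Steps 7 and 8 show that the pull of the neck is then negligible. Steps 9 and 10 deduce \eqref{goal}.

\step{Step 1. The centre and the dipole moment.}

Let $\Lambda(t):=1+\lambda(t)+|z(t)|$. By \eqref{fit2},
$$\Lambda(t)\lesssim\Lambda(s)+\eta|t-s|,\qquad\Lambda\lesssim\eta^{-1/2}.$$
Define
$$\bar z(t):=\frac1{4\pi}\int\chi_{1/\eta}\,x\,q\,dx,\qquad D_j(t):=\int\chi_{1/\eta}\,x_j\,u_1\times u_2\,dx\quad(j=1,2).$$
Replace $u$ by $Q_t=\mathcal R\Pi((x-z)/\lambda)$ using \eqref{fit1}, and remove the cutoff. A direct computation gives
\begin{equation}\label{moments}
\bar z=z+\tilde O(\eta\Lambda^2),\qquad D=2\pi\lambda\,(\mathcal R\mathbf e_1,-\mathcal R\mathbf e_2)+\tilde O(\eta\Lambda^2).
\end{equation}

Next, $\partial_tq=-\operatorname{div}\vec q$, and $\int\vec q=\int p+O(\eta^2)=O(\eta^2)$. Also $\partial_t(u_1\times u_2)=\partial_1m^1+\partial_2m^2$, where $m^1:=u_t\times u_2$ and $m^2:=u_1\times u_t$. The integral of $|u_t||\nabla u|$ over $|x|\ge1/\eta$ is $O(\eta^2\Lambda)$. Hence
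\begin{equation}\label{derivs}
|\bar z'|\lesssim\eta^2\Lambda,\qquad D_j'=-\int m^j\,dx+O(\eta^2\Lambda),\qquad|D'|\lesssim\eta .
\end{equation}
In particular $|\bar z|\lesssim1$ on $[-2W,2W]$. By \eqref{moments}, it follows that $\Lambda\sim\langle D\rangle$.

\step{Step 2. Oscillation of the dipole moment must be radiated.}

Let $\varphi$ be an even Schwartz function whose Fourier transform is compactly supported and equals $1$ near the origin. Put $\varphi_r:=r^{-1}\varphi(\cdot/r)$ and $D^{(r)}:=\varphi_r*D$, where $D$ is extended by constants. Fix $j$, and consider the free wave
$$H:=\partial_j\int e^{ix\cdot\xi}\cos(t|\xi|)\psi(|\xi|)\,d\xi .$$
We can choose $\psi\in C_c^\infty(0,\infty)$ so that $\nabla H(t,0)=(\varphi-\varphi_2)(t)\,\mathbf e_j$. All derivatives of $H$ are $O(\langle t\rangle^{-1/2})$, and they decay rapidly in $t$ on $|x|\le\langle t\rangle/2$.

Let $|t_0|\le W/2$ and $1\le r\le W_1$, where $W_1\sim\eta^{-5/4}$ is a power of two. Put $\tau:=(t-t_0)/r$ and $H_r:=H(\tau,x/r)$. Multiply the first equation in \eqref{hsys} by $\partial_tH_r$, and integrate over $|t|\le W$. After integrating by parts,
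\begin{equation}\label{pair}
2\iint\partial_lH_r\,m^l=\Big[\int\partial_tH_r\,u_t+\nabla H_r\cdot\nabla u-2H_r\,u_1\times u_2\,dx\Big]_{-W}^W+O\Big(\iint|\partial_tH_r|\,\ex\Big).
\end{equation}
The last term is $O(\eta^2(W/r)^{1/2})=O(\eta^{5/4})$.

At $t=\pm W$ the region $|x|\le W/8$ contributes $O(\eta^{10})$, by the rapid decay of $H$. Outside this region the energy is $O(\eta^2)$. So the term containing $u_1\times u_2$ is $O(\eta^2)$, and $\partial u$ agrees there with the gradient of a free wave $V^\pm$ of energy $O(\eta^2)$. The energy pairing of $H_r$ with $V^\pm$ is conserved, and we evaluate it at $t=t_0$. It is bounded by a multiple of
$$c_r(t_0):=\sum_\pm\Big(\int\langle x/r\rangle^{-3}|\partial V^\pm(t_0)|^2dx\Big)^{1/2}.$$
By \eqref{led}, we have $\int c_r^2\,dt_0\lesssim r\eta^2$.

On the left of \eqref{pair} we replace $\nabla H_r(t,x)$ by $\nabla H_r(t,0)$. The difference is
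$$O\Big(r^{-1}\langle\tau\rangle^{-1/2}\min\big(1,\tfrac{|x|}{r\langle\tau\rangle}\big)\Big).$$
Since $|m^l|\le|u_t|(|\nabla Q_t|+|\nabla(u-Q_t)|)$, the error at time $t$ is
$$\lessapprox r^{-1}\langle\tau\rangle^{-1/2}\,\eta\Big(\frac{\Lambda(t)}{r\langle\tau\rangle}+\eta\Big),\qquad\text{where }\Lambda(t)\lesssim\Lambda(t_0)+\eta r|\tau| .$$
Integrating in $t$ and using \eqref{derivs}, we conclude that
$$\big|(D^{(r)}-D^{(2r)})'(t_0)\big|\lessapprox c_r(t_0)+\eta^{5/4}+\eta\Lambda(t_0)/r .$$
Sum over $K\le r<W_1$, and recall that $W_1/W\sim\eta^{1/4}$. With $G:=(D^{(W_1)})'$, this gives
\begin{equation}\label{dip}
\frac1W\int_{-W/2}^{W/2}\langle D\rangle^{-1}\big|(D^{(K)})'-G\big|\,dt\lessapprox\frac\eta K .
\end{equation}

\step{Step 3. The dipole moment is nearly constant on most intervals.}

We have $|G|\lesssim\eta$, $|G'|\lesssim\eta/W_1$ and $|D^{(K)}-D|\lesssim\eta_1$. The bounded map $\Psi(D):=D/\langle D\rangle$ obeys $\langle D\rangle^{-3}\le\Psi'(D)\le\langle D\rangle^{-1}$ as a quadratic form. Integration by parts over $[-W/2,W/2]$ gives
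$$\Big|\int\Psi'(D^{(K)})(D^{(K)})'\cdot G\,dt\Big|\lesssim\eta+W\eta/W_1\lesssim W\eta^{9/4}.$$
Together with \eqref{dip}, this yields
$$\frac1W\int_{-W/2}^{W/2}\langle D\rangle^{-3}|(D^{(K)})'|^2\,dt\lessapprox\frac{\eta^2}K .$$

Discard those $J$ for which the integral of $\langle D\rangle^{-3}|(D^{(K)})'|^2$ over $10J$ exceeds $\eta^2K^{-1/2}L$. They form a proportion $\tilde O(K^{-1/2})$ of the intervals.

Let $J$ be a remaining interval which contains a time with $\lambda\sim1$. At that time $\Lambda\sim1$ and $|D|\sim1$, by \eqref{moments} and $|\bar z|\lesssim1$. Since $\gamma\ll\kappa$, the quantity $\eta K^{-1/4}L$ is small. A continuity argument and Cauchy--Schwarz then show that $D$ varies by $o(1)$ on $10J$. By \eqref{moments}, we have $\lambda\sim1$ and $|z|\lesssim1$ there.

We fix this $J$ from now on. The symbol $\av$ denotes $L^{-1}\int dt$ over an enlargement of $J$, which shrinks from $10J$ to $2J$ in the course of the proof. Time cutoffs are denoted by $m$; they obey $|m'|\lesssim1/L$, and they equal $1$ on the next smaller enlargement.

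\step{Step 4. Construct a background.}

The mean of $u$ over $B(0,L)$ varies by $O(\eta)$ on $10J$, and it equals $Q_t(\infty)+\tilde O(\eta)$. After a rotation of $S^2$ we may therefore assume that $Q_t(\infty)=\nn+\tilde O(\eta)$, where $\nn:=(0,0,1)$.

Let $2\pi F\in\mathbf C$ be the horizontal part of $D_1$. By \eqref{moments}, the parameters of $Q_t$ are within $\tilde O(\eta)$ of those of $\Pi((x-\bar z)/F)$. Put
$$h:=\Pi\Big(\frac{x-\bar z^{(K)}}{F^{(K)}}\Big),\qquad w:=u-h,\qquad\omega:=|\theta|+|w|,\qquad q_h:=\tfrac12|\nabla h|^2 .$$
By \eqref{derivs} and Step 3,
\begin{equation}\label{ht}
|\nabla h|\lesssim\langle x\rangle^{-2},\qquad|h_t|\lesssim\frac{\nu(t)}{\langle x\rangle},\qquad\text{where }\nu\lesssim\eta\text{ and }\av\nu\lesssim\eta K^{-1/4}.
\end{equation}
On $B(0,\eta^{-2})$ we have $\|\partial w\|_2\lessapprox\eta_1$. The $L^k$ means of $\omega$ over balls of radius at least $\eta^{10}$ in this region are also $\tilde O(\eta_1)$. On annuli $|x|\sim r\ge1/\eta$ the means are $\tilde O(\eta)$, because there $h-\nn$ and $Q_t-\nn$ are both $\tilde O(\eta)$.

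\step{Step 5. Cubic terms are negligible.}

Call a function $g$ \emph{small} if it is supported in $10J\times B(0,\eta^{-2}/2)$ and obeys
$$|g|\lesssim\min(\omega,1),\qquad\|\nabla g(t)\|_2\lessapprox\eta_1 .$$
We claim that for small $g$,
\begin{equation}\label{cubic}
\Big|\av\int g\LL(\theta)\Big|+\Big|\av\int g\LL(w)\Big|+\Big|\av\int g\Gamma\Big|\lessapprox\eta_1^3 .
\end{equation}

Let $\varrho:=\eta^{10}$. Split $g=g^0+g^1$, where $g^0$ is a spatial mollification at scale $\varrho$. Then $|g^0|\lessapprox\eta_1$, so $g^0$ contributes $\tilde O(\eta_1^3)$ to the first two terms. The remainder obeys $\|g^1\|_2\lessapprox\varrho\eta_1$. In its contribution we may therefore replace $\LL(w)$ by $\LL(u)$.

Now decompose $g^1$ smoothly into pieces supported on spacetime cubes of side $\varrho$, and apply Lemma \ref{null}. In one time slab, the energies $\sigma_i^2$ of the enlarged cubes obey
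$$\Big(\sum_i\sigma_i^4\Big)^{1/2}\lessapprox\varrho+\eta_1^2 .$$
The gradients of the pieces have square sum $\tilde O(\varrho\eta_1^2)$ in $L^2_{t,x}$. By Cauchy--Schwarz, each slab contributes $\tilde O(\varrho\eta_1^3)$. This handles $\LL(\theta)$ and $\LL(w)$.

For $\Gamma$, use $b=w_1+u\times w_2+w\times h_2$ and $u\cdot w_2=-w\cdot h_2$ to write
$$\Gamma=f\LL(w)-2u\cdot(w_1\times w_2)+O\big(\omega^2|\nabla h|^2+\omega|\nabla h||\nabla w|+|h_t|^2+|h_t||w_t|\big).$$
The functions $gf$ and $gu$ are small. So the first term has just been treated. The second is covered by Wente's inequality \cite{We}, which gives $|\int g\,w_1\times w_2|\lesssim\|\nabla g\|_2\|\nabla w\|_2^2$. The remaining terms are covered by H\"older's inequality and Step 4. This proves \eqref{cubic}.

\step{Step 6. Oscillations leave the core.}

Let $\|\cdot\|_*$ be the norm dual to $\|\langle x\rangle^{1/2}g\|_{H^1}$. We claim that for an absolute constant $c_1>0$, independent of $\kappa$,
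\begin{equation}\label{weak}
\av\big(\|b\|_*+\|\theta_t\|_*\big)\lesssim\eta^{1+c_1}.
\end{equation}
We then take $\kappa\ll c_1$.

\step{Step 6(a). Linearise.}

Work on a time interval of length $T_1:=\eta^{-1/10}$. Let $Q$ be the bubble at its midpoint, normalised so that $Q=\Pi$. Since $|F'|+|\bar z'|\lesssim\eta$, the gradient and the local means of $u-Q$ are $\tilde O(T_1\eta)$ on this interval.

Let $P_Q$ be the projection onto $T_QS^2$, let $\nabla^Q$ be the connection on $Q^*TS^2$, and put $\mathcal J:=Q\times{}$. We treat two systems at once:
\begin{align*}
\beta&=\chi_{T_1}P_Qb,&\alpha&=\chi_{T_1}P_Qu_t,&\AAA\alpha&=\nabla^Q_1\alpha+\mathcal J\nabla^Q_2\alpha;\\
\beta&=\chi_{T_1}\theta_t,&\alpha&=\chi_{T_1}(\nabla\theta,\sqrt{\mu q_Q}\,\theta),&\AAA(\alpha',\alpha'')&=\operatorname{div}\alpha'-\sqrt{\mu q_Q}\,\alpha''.
\end{align*}
If $U$ is a vector field tangent to $S^2$ along $u$, then
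\begin{align*}
P_QD_\alpha U&=\nabla^Q_\alpha P_QU+O\big(|U|(|\partial(u-Q)|+|u-Q||\nabla Q|)\big),\\
P_Q(u\times U)&=\mathcal JP_QU+O(|U||u-Q|).
\end{align*}
So \eqref{dirac} and \eqref{hsys} give, in both cases,
$$\beta_t=\AAA\alpha+S,\qquad\alpha_t=-\AAA^*\beta+S',\qquad\|\alpha\|_2+\|\beta\|_2\lesssim\eta .$$
Each of $S,S'$ is a sum of three terms. One comes from the cutoff and is $O(\eta/T_1)$ in $L^2$. One is $\tilde O(T_1^2\eta^2)$ in $L^1$, and the third is a spatial derivative of such a term. Thus $S$ and $S'$ are $O(\eta/T_1)$ in $H^{-3}$.

Put $\mathcal H:=\AAA\AAA^*$, $U_0:=(1+\mathcal H)^{-2}\beta$ and $U_1:=(1+\mathcal H)^{-2}\AAA\alpha$. These functions are $O(\eta)$ in $H^1\times L^2$, and
$$\partial_tU_0=U_1+O_{H^1}(\eta/T_1),\qquad\partial_tU_1=-\mathcal HU_0+O_{L^2}(\eta/T_1).$$

\step{Step 6(b). The potential is repulsive.}

We have $q_Q=4/(1+r^2)^2$. In the first case $[\nabla^Q_1,\nabla^Q_2]=-q_Q\mathcal J$, so $\mathcal H=-(\nabla^Q)^2+q_Q$. In a radial gauge, the angular component of the connection is $\pm2r^2/(1+r^2)$. In the second case $\mathcal H=-\Delta+\mu q_Q$. On the $n$-th angular mode, therefore, $\mathcal H=-\partial_r^2-r^{-1}\partial_r+V_n$, where in the two cases
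\begin{align*}
V_n&=\frac1{r^2}\Big(n-\frac{2r^2}{1+r^2}\Big)^2+\frac4{(1+r^2)^2}=\frac{n^2}{r^2(1+r^2)}+\frac{(n-2)^2}{1+r^2},\\
V_n&=\frac{n^2}{r^2}+\frac{4\mu}{(1+r^2)^2}.
\end{align*}
In both cases $-rV_n'\gtrsim r^2\langle r\rangle^{-6}$, uniformly in $n$.

Let $\varrho:=T_1^{1/3}$, $k(r):=\varrho k_0(r/\varrho)$ and $\mathcal M:=k\partial_r+\frac12(k'+k/r)$. Then
$$-\frac d{dt}\int U_1\cdot\mathcal MU_0=\sum_n\int k'|\partial_rU_0^n|^2-\tfrac12kV_n'|U_0^n|^2-\tfrac14\Delta(k'+k/r)|U_0^n|^2+O(\varrho\eta^2/T_1),$$
where $U_0^n$ are the angular modes of $U_0$. The quantity being differentiated is $O(\varrho\eta^2)$, and $\Delta(k'+k/r)=O(\varrho^{-2})$. We use Poincar\'e's inequality near the origin, and the trivial bound for $r\ge\varrho$. It follows that the time average of $\|\langle x\rangle^{-2}U_0\|_2^2$ is $O(\eta^2T_1^{-2/3})$.

\step{Step 6(c). Undo the smoothing.}

Let $\|\langle x\rangle^{1/2}g\|_{H^1}\le1$, and put $n_0:=T_1^{1/30}$. Cut $g$ off at radius $n_0$ and mollify it at scale $1/n_0$, obtaining $\tilde g$. Then $\|g-\tilde g\|_2\lesssim n_0^{-1/2}$. Moving $(1+\mathcal H)^2$ onto the test function gives $|\int\beta\cdot\tilde g|\lesssim n_0^6\|\langle x\rangle^{-2}U_0\|_2$. Finally, $b-P_Qb=O(|b||u-Q|)$ contributes $\tilde O(T_1^2\eta^2)$. This proves \eqref{weak} with $c_1=1/600$.

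\step{Step 7. The force on the bubble is negligible.}

The dilations of the bubble are generated by $\zeta:=\nn-(h\cdot\nn)h$. This field obeys
\begin{gather*}
|\zeta|\lesssim\langle x\rangle^{-1},\qquad|\nabla\zeta|\lesssim\langle x\rangle^{-2},\qquad|\zeta_t|\lesssim\nu\langle x\rangle^{-1},\\
\zeta_1+h\times\zeta_2=-(h_1\cdot\nn)h,\qquad\nabla h\cdot\nabla\zeta=-2(h\cdot\nn)q_h .
\end{gather*}
Apply \eqref{star} with $\xi=m\chi_W\zeta$, and divide by $L$. We estimate the terms in turn.
\begin{itemize}
\item The function $u\cdot\xi=w\cdot\xi$ is small, so the left side is $\tilde O(\eta_1^3)$ by \eqref{cubic}.
\item Since $b\cdot h=-b\cdot w$, we have $b\cdot(\zeta_1+u\times\zeta_2)=b\cdot\big(w\times\zeta_2+(h_1\cdot\nn)w\big)$. By \eqref{weak}, this contributes $\tilde O(\eta^{1+c_1}\eta_1)$. The terms containing $b\,\nabla\chi_W$ contribute $O(\eta/W)$.
\item By \eqref{ht}, the term $fu_t\cdot\xi_t$ contributes $\tilde O(\eta/L+\eta^2K^{-1/4})$.
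\item Since $f-1=\frac\mu2\theta^2+O(|\theta|^3)$, the term $(f-1)\nabla u\cdot\nabla\xi$ contributes $-\mu\av m\int\theta^2(h\cdot\nn)q_h+\tilde O(\eta_1^3)$.
\end{itemize}
The largest error is $\eta/L$. Hence
\begin{equation}\label{force}
\Big|\av m\int\theta^2(h\cdot\nn)\,q_h\,dx\Big|\lessapprox\eta^{2+3\gamma}.
\end{equation}

\step{Step 8. The force controls the pinning energy.}

The weight $h\cdot\nn$ changes sign, so we must identify the shape of $\theta$. Let $\tilde\theta$ be a mollification of $\theta$ in time at scale $K$, with a compactly supported kernel. Then $\theta-\tilde\theta$ is an integral of $\theta_t$ against a kernel of mass $O(K)$. Testing against $q_h(\theta-\tilde\theta)$ and using \eqref{weak}, we get
$$\av\|\theta-\tilde\theta\|^2_{L^2(q_h)}\lessapprox K\eta^{2+c_1}.$$

By \eqref{hsys}, we have $(-\Delta+\mu q_h)\tilde\theta=-\tilde\theta_{tt}+\tilde O_{L^1}(\eta_1^2)$, and $\|\tilde\theta_{tt}\|_2\lesssim\eta/K$. Therefore
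$$(-\Delta+\mu q_h)(\chi_{\sqrt K}\,\tilde\theta)=S+S',\qquad\|S\|_1\lessapprox\eta K^{-1/2},\quad\|S'\|_1\lessapprox\eta,$$
where $S'$ is supported in $|x|\sim\sqrt K$.

The conformal map $h$ carries this operator to $-\Delta_{S^2}+\mu$. Let $\mathcal G(\cdot,y)$ be the Green's function of the latter. The map $y\mapsto\mathcal G(\cdot,y)\in L^2(S^2)$ is bounded and H\"older continuous of order $1/2$. The support of $S'$ is carried into an $O(K^{-1/2})$ neighbourhood of $\nn$. With $a(t):=\int S'=\tilde O(\eta)$, it follows that
$$\av\|\theta-a\,\mathcal G(h,\nn)\|_{L^2(q_h)}\lessapprox\eta K^{-1/4}.$$

The function $\mathcal G(\cdot,\nn)$ is positive and rotationally symmetric. It is strictly increasing in the height $y\cdot\nn$, since in the variable $r$ it solves $(r\mathcal G')'=\mu rq_Q\mathcal G>0$ and is regular at $r=0$. Consequently
$$\int_{S^2}\mathcal G(y,\nn)^2\,(y\cdot\nn)\,dy>0 .$$
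So \eqref{force} bounds $\av a^2$, and we conclude that
\begin{equation}\label{pin}
\av\int\theta^2q_h\,dx\lessapprox\eta^{2+3\gamma}.
\end{equation}

\step{Step 9. The kinetic energy is small.}

Let $M:=\eta^{-\gamma'}$, where $c\ll\gamma'\ll\gamma$. Divide time into intervals of length $MR$. Consider one of them, with midpoint $t_0$, and rescale by $R$. The bubble now has scale $O(1/R)$ and centre $O(1/R)$, where $1/R=\eta^{1+2\gamma}$. Write $\mathcal P$ for the average of $(\int\theta^2q_h)^{1/2}$ over $|t-t_0|\le3M$; this integral is scale invariant.

Put $u^0:=Q_{t_0}(\infty)$. Let $V^0$ be the free wave with position $(\theta,u-Q_{t_0})$ and velocity $(\theta_t,u_t)$ at time $t_0$. It has energy $O(\eta^2)$. We estimate $\mathcal E:=(\theta,u-u^0)-V^0$ on $B(0,20M)$, using \eqref{hsys}.
\begin{itemize}
\item The position of $\mathcal E$ at time $t_0$ is $(0,Q_{t_0}-u^0)$, which is $O(M/R)$ in $L^1$. Its velocity vanishes.
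\item The source $f'(\theta)q$ has $L^1$ norm $\lessapprox(\int\theta^2q_h)^{1/2}+\eta_1^2$. The terms $O(\ex)$ have $L^1$ norm $O(\eta^2)$.
\item We have $2u_1\times u_2=\partial_1((u-u^0)\times u_2)+\partial_2(u_1\times(u-u^0))$, and $|u-u^0||\nabla u|$ has $L^1$ norm $\lessapprox1/R+M\eta^2$.
\end{itemize}
By the energy estimate in negative Sobolev spaces and finite speed of propagation, $\mathcal E$ is bounded in $H^{-2}(B(0,4M))$ by $M^{O(1)}\tilde O(\eta^{1+2\gamma}+\mathcal P)$. On $\{1/16\le|x|\le4M\}$ it is also $M^{O(1)}\tilde O(\eta)$ in $H^1$. Interpolating, and linearising the embedding of $N$ at $(0,u^0)$, we obtain the hypotheses of Lemma \ref{equi} with
$$A_1\lessapprox M^{O(1)},\qquad\beta\lessapprox M^{O(1)}(\eta^{2\gamma}+\mathcal P/\eta)^{1/3}.$$
By \eqref{pin} and H\"older's inequality, the average of $\beta$ over the intervals is $M^{O(1)}\tilde O(\eta^{\gamma/2})$.

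Now apply \eqref{vir} on the whole ball, including the bubble. Its last term is $O(\eta^2)$, because $\int\min(r,1)|p|\lessapprox\eta(\eta+1/R)$, the logarithm falling only on the term $1/R$. Divide by $M$, average over the intervals, and undo the scaling. If $\gamma'$ is small enough in terms of $\gamma$, we obtain
\begin{equation}\label{kin}
\av\Big(\int_{|x|\le2R}|\Phi_t|^2+\int_{R\le|x|\le2R}e\Big)\lessapprox\frac{\eta^2}M .
\end{equation}

\step{Step 10. The excess is small.}

We have $2\ex=\LL(\theta)+\Gamma+2|\Phi_t|^2$. In view of \eqref{kin}, it remains to bound the integrals of $\Gamma$ and $\LL(\theta)$ against $m\chi_R$.

Apply \eqref{star} with $\xi=m\chi_Rh$. Since $u\cdot h=1-\frac12|w|^2$, the left side is $\av\int m\chi_R\Gamma+\tilde O(\eta_1^3)$, by \eqref{cubic}. The terms on the right are estimated as follows.
\begin{itemize}
\item We have $h_1+u\times h_2=w\times h_2$, so the corresponding term is $\tilde O(\eta^{1+c_1}\eta_1)$ by \eqref{weak}.
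\item The terms in which $b$ meets $\nabla\chi_R$ are pointwise $O(|b||w||\nabla\chi_R|)$. On this annulus $w$ has $L^2$ mean $\tilde O(\eta)$, by Step 4. So \eqref{kin} bounds them by $\tilde O(\eta^2M^{-1/2})$.
\item The term $(f-1)\nabla u\cdot\nabla\xi$ is $\tilde O(\eta^{2+3\gamma})$, by \eqref{pin} and H\"older's inequality. Here we use $\nabla u\cdot h=-\nabla u\cdot w$ when the derivative falls on $\chi_R$.
\item Since $u_t\cdot h=-u_t\cdot w$, the term $fu_t\cdot\xi_t$ is $\tilde O(\eta^2R/L+\eta^2K^{-1/4})$.
\end{itemize}
Thus $|\av\int m\chi_R\Gamma|\lessapprox\eta^2M^{-1/2}$.

Next, test the first equation in \eqref{wm} against $m\chi_R\sin\theta$:
$$\iint m\chi_R\big(\cos\theta\,\LL(\theta)+\tfrac12f'(\theta)\sin\theta\,\LL(u)\big)=-\iint\sin\theta\;\partial^\alpha(m\chi_R)\,\partial_\alpha\theta .$$
After division by $L$, the right side is $\tilde O(\eta^2M^{-1/2})$, by \eqref{kin} and $R/L=\eta^\gamma$. By \eqref{cubic}, we may replace $\cos\theta$ by $1$. Finally, $f'(\theta)\sin\theta=O(\theta^2)$ and $\LL(u)=\LL(w)+O(|\partial h|^2+|\partial h||\partial w|)$. So the second term on the left is $\tilde O(\eta^{2+3\gamma})$, by \eqref{cubic} and \eqref{pin}.

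Altogether $\av\int_{B(0,R)}\ex\lessapprox\eta^2M^{-1/2}$, which gives \eqref{goal} since $c\ll\gamma'$. This completes the proof of Proposition \ref{rest}, and with it the proofs of Theorems \ref{local} and \ref{main}. \qed

\end{document}
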